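# The $L^2$-Alexander torsion, the harmonic norm and the cusp shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $L^2$-Alexander torsion of a hyperbolic 3-manifold is a function of $t>0$ whose value at $t=1$ gives the volume. We determine the next term of its expansion at $t=1$. For a closed manifold the function is real-analytic there, and its second derivative gives the harmonic norm of the cohomology class. For a cusped manifold it has a logarithmic singularity, whose coefficient is the quadratic form of the cusp shape. In particular, the Fuglede–Kadison determinant of a twisted Neumann–Zagier matrix of a hyperbolic knot detects the normalized length of the longitude.

## 1. Introduction

The $L^2$-Alexander torsion $\tau^{(2)}(M,\phi)(t)$ of a 3-manifold $M$ and a class $\phi\in H^1(M;\mathbb R)$ was introduced by Li–Zhang [LZ] for knots and by Dubois–Friedl–Lück [DFL1] in general. Garoufalidis and Yoon [GY] expressed it through the twisted Neumann–Zagier matrices of an ideal triangulation. Its geometric content is understood at two places. At $t=1$ it equals $e^{\operatorname{vol}(M)/6\pi}$ [LS]. As $t\to\infty$, its degree is the Thurston norm [Li, FL], and its leading coefficient is related to the guts [BFH]. In between, Liu [Li] proved positivity, continuity and a convexity property. To our knowledge, its behavior near $t=1$ has not been determined for any hyperbolic manifold.

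The aim of this paper is to determine that behavior for all hyperbolic 3-manifolds of finite volume (Theorems 3.1 and 3.2). With $t=e^s$, the answer is
$$\log\tau^{(2)}(M,\phi)(e^s)=\frac{\operatorname{vol}(M)}{6\pi}+\frac{1}{4\pi}\begin{cases}\|\phi\|^2s^2+\cdots&\text{if $M$ is closed,}\\[2pt] \mathcal E(\phi)\,s^2\log\frac1{|s|}+\cdots&\text{if $M$ has cusps.}\end{cases}$$
Here $\|\phi\|$ is the harmonic norm and $\mathcal E$ is the Dirichlet energy on the cusp tori. Thus, for a closed manifold, one function contains the volume, the harmonic norm and the Thurston norm. For a knot, it contains the same two quantities that appear in the Neumann–Zagier expansion of the volume under Dehn filling [NZ]. Our results are local, and we do not compute the function away from $t=1$.

The difficulty is that the relevant operator is not invertible, so its determinant cannot be expanded in $s$. We cut a finite cover of $M$ along a quasi-Fuchsian surface. This turns the determinant into a critical value of a function built from invertible operators. At $s=0$ the critical point is the Dirichlet energy on the sphere at infinity, and the absence of invariant line fields makes it nondegenerate.

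Several ideas have antecedents. Our critical value formula is an operator version of the Bethe formula for determinants on trees [WF, BBGSS]. Its critical point equation resembles the renormalization of Dirichlet forms on fractals [Sa], and its linearization resembles the derivative of the skinning map [Mc]. The description of $\ell^2$-cohomology by boundary values follows Bourdon–Pajot [BP].

Section 2 fixes notation, and Section 3 states the theorems. Section 4 moves the problem to the sphere at infinity, and Section 5 proves the critical value formula. The theorems are proved in Section 6 and illustrated with the figure-eight knot in Section 7.

## 2. The $L^2$-Alexander torsion and two quadratic forms

Throughout, $M$ is an oriented hyperbolic 3-manifold of finite volume with $c\ge0$ cusps, and $G=\pi_1(M)$. Cell structures refer to the compact core. Hilbert spaces are real, and are complexified when we take spectra or Fourier transforms.

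For $G$-equivariant operators, $\dim$, $\operatorname{tr}$ and $\|\cdot\|_p$ refer to the von Neumann trace, and $\|\cdot\|$ is the operator norm. We write $\det x=\exp\operatorname{tr}\log|x|$ for the regular Fuglede–Kadison determinant, and use its standard properties [Lü, Chapter 3]. By Brown [Br], an endomorphism $x$ has a measure $\mu_x$ on its spectrum such that
$$\log\det(1-zx)=\int\log|1-z\lambda|\,d\mu_x,\qquad \operatorname{tr}x^m=\int\lambda^m\,d\mu_x,\qquad\int|\lambda|^3d\mu_x\le\|x\|_3^3.\tag{2.1}$$

The number $\tau^{(2)}(M,\phi)(t)$ is the $L^2$-torsion of the cellular complex of the universal cover, after the substitution $g\mapsto t^{\phi(g)}g$. It is defined up to a factor $t^r$, and is symmetric under $t\mapsto t^{-1}$ up to such a factor [DFL1, DFL2]. Hence there is a unique even function $F_M$ on $H^1(M;\mathbb R)$ such that
$$F_M(s\phi)=\log\tau^{(2)}(M,\phi)(e^s)$$
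for a suitable representative. We have $F_M(0)=\operatorname{vol}(M)/6\pi$ [LS]. Under a finite cover, $F_M$ is multiplied by the degree.

If $M$ is closed, the *harmonic norm* is $\|\phi\|^2=\int_M|\omega|^2$, where $\omega$ is the harmonic representative of $\phi$; see [BD]. If $M$ has cusps, each cusp torus $\mathbb T$ has a conformal structure. Let $\mathcal E_{\mathbb T}$ be the quadratic form on $H^1(\mathbb T;\mathbb R)$ given by the Dirichlet energy of the harmonic representative. It has determinant 1 in an integral basis. Put
$$\mathcal E(\phi)=\sum_{\mathbb T}\mathcal E_{\mathbb T}(\phi|_{\mathbb T}).$$
Both $\|\phi\|^2$ and $\mathcal E(\phi)$ are multiplied by the degree under finite covers.

## 3. Hyperbolic geometry from the $L^2$-Alexander torsion

### 3.1. Closed manifolds

**Theorem 3.1.** If $M$ is closed, then $F_M$ is real-analytic near $0$, and
$$F_M(\phi)=\frac{\operatorname{vol}(M)}{6\pi}+\frac{\|\phi\|^2}{4\pi}+O(\|\phi\|^4).$$

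In particular, $F_M$ is strictly convex near $0$. For comparison, the $L^2$-Alexander torsion of a graph manifold is piecewise monomial [DFL1].

### 3.2. Cusped manifolds

**Theorem 3.2.** If $M$ has cusps and $\phi\in H^1(M;\mathbb R)$, then as $s\to0$,
$$F_M(s\phi)=\frac{\operatorname{vol}(M)}{6\pi}+\Big(\frac{\mathcal E(\phi)}{4\pi}+o(1)\Big)\,s^2\log\frac1{|s|}.$$

Suppose that $M$ is a knot complement in $S^3$ and $\alpha$ is the abelianization. Let $\zeta$ be the cusp shape, so that the meridian and the longitude act by the translations $1$ and $\zeta$. Then $\mathcal E(\alpha)=|\zeta|^2/|\operatorname{Im}\zeta|$.

**Corollary 3.3.** The $L^2$-Alexander torsion of a hyperbolic knot determines $|\zeta|^2/|\operatorname{Im}\zeta|$, the squared normalized length of the longitude. It is never twice differentiable at $t=1$.

### 3.3. Twisted Neumann–Zagier matrices

Let $M$ have one cusp, and let $\alpha\colon G\to\mathbb Z$ be a homomorphism. Let $\mathbf B$ be the twisted Neumann–Zagier matrix of an ordered ideal triangulation whose $Z$-curves have infinite order. By [GY, Theorem 3.3], its twisted Fuglede–Kadison determinant is
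$$\det(\mathbf B,\alpha)(t)=t^r\,\tau^{(2)}(M,\alpha)(t)\,\max\{1,t^a\}$$
for some $r\in\mathbb R$ and $a\in\mathbb Z$. Theorem 3.2 therefore gives the following.

**Corollary 3.4.** As $s\to0$,
$$\tfrac12\log\big(\det(\mathbf B,\alpha)(e^s)\,\det(\mathbf B,\alpha)(e^{-s})\big)=\frac{\operatorname{vol}(M)}{6\pi}+\frac{|as|}2+\Big(\frac{\mathcal E(\alpha)}{4\pi}+o(1)\Big)s^2\log\frac1{|s|}.$$

## 4. Quasi-Fuchsian surfaces and the sphere at infinity

### 4.1. Walls, pieces and discs

Call $C<G$ a *wall group* if it is a quasi-Fuchsian group of a closed oriented surface, without parabolics, and the convex hulls of the circles $g\Lambda_C$, $g\in G/C$, are pairwise disjoint. Closed quasi-Fuchsian surface subgroups without parabolics exist [KM, BC]. For such a subgroup, only finitely many double cosets violate the last condition, and the subgroup is separable [Ag, Wi]. So it is a wall group in a finite cover. Both theorems are unaffected by passing to finite covers, and from now on we fix a wall group $C$.

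The group $C$ is carried by an embedded surface $\Sigma$. Put $n=-\chi(\Sigma)$, and let $N$ be the compact core of $M$ cut along $\Sigma$. The lifts of $\Sigma$ to $\mathbb H^3$ are the *walls*, and the components of their complement are the *pieces*. Pieces and walls are the vertices and edges of a tree.

The limit circle of a wall cuts $S^2$ into two *discs* $\Omega$ and $\Omega^*$. We write $\Omega^\pm$ for the two discs preserved by $C$. The discs *of a piece* are those lying beyond its walls, so every disc belongs to exactly one piece. The *children* of $\Omega$ are the discs, other than $\Omega^*$, of the piece to which $\Omega^*$ belongs.

The stabilizer $H$ of a piece is geometrically finite, and its domain of discontinuity is the union of the discs of the piece. Its Kleinian manifold, with truncated cusps, is a component of $N$. Its limit set has area zero, and its critical exponent is less than 2 [Su2, Tu]. So the children of $\Omega$, which are relatively compact in $\Omega$, fill it up to a null set. Distinct walls are a definite distance apart, so the diameters of the $m$-th generation descendants of $\Omega$ tend uniformly to $0$.

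Let $\mathcal H_\Omega$ be the space of $L^2$ harmonic 1-forms on $\Omega$. Let $\mathcal H=\bigoplus_\Omega\mathcal H_\Omega$, and let $e_\Omega$ be the projections onto the summands. Then $\dim\mathcal H=2n$. For an operator $x$ on $\mathcal H$, put $\mathbb E x=\sum e_\Omega xe_\Omega$. Let $\mathfrak Z$ be the Banach space of bounded self-adjoint equivariant operators with $\mathbb EZ=Z$, and let $\mathfrak Z_0$ be its traceless part.

Let $\mathcal P$ be the orthogonal projection of the $L^2$ 1-forms on $S^2$ onto the exact ones. Away from the diagonal its kernel is harmonic in both variables, and it satisfies
$$|\mathcal P(z,w)|^2=\frac1{2\pi^2|z-w|^4}.\tag{4.1}$$

Consider a family of disjoint discs that fills $S^2$ up to a null set. The orthogonal complement of the sum of their spaces $\mathcal H_\Omega$ is spanned by the forms $df$ and $*df$, with $f$ compactly supported in one of the discs. So this sum is $\mathcal P$-invariant. Applying this to the discs of each piece, we obtain a projection $P$ on $\mathcal H$. Applying it to the two discs of each wall, we obtain a projection $Q$. Both have trace $n$, since the Hodge star exchanges range and kernel. By construction,
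$$\mathbb EP=\mathbb EQ.\tag{4.2}$$

### 4.2. Twisting

For a finite complex mapping to $M$, consider the $\ell^2$-cochains on its pullback to $\mathbb H^3$. Let $\hat\phi$ be multiplication by the function on cells that vanishes on chosen orbit representatives and satisfies $\hat\phi(g\sigma)=\hat\phi(\sigma)+\phi(g)$. The twisted coboundary is $e^{\hat\phi}de^{-\hat\phi}$.

Call an operator $x$ *tame* if it is a norm limit of equivariant operators of finite propagation, and $\phi\mapsto e^{i\hat\phi}xe^{-i\hat\phi}$ is analytic in norm. Tame operators are closed under sums, products, adjoints and holomorphic functional calculus.

A *module* is the range of a tame projection $e$. On it we use $e\hat\phi e$, again denoted $\hat\phi$. The operator $\hat\phi-e\hat\phi e-(1-e)\hat\phi(1-e)$ is tame. So the Dyson series shows that, for a tame map $x$ between modules,
$$x_\phi=e^{\hat\phi}xe^{-\hat\phi}$$
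is bounded, equivariant and analytic in $\phi$ near $0$. Moreover $(xy)_\phi=x_\phi y_\phi$.

For a tame endomorphism $y$, the trace of $y_{s\phi}$ is constant for imaginary $s$, hence for all small $s$. Taking $y=x^{-1}[\hat\phi,x]$, we see that
$$\log\det x_\phi\ \text{ is affine in }\phi\text{ whenever $x$ is tame and invertible.}\tag{4.3}$$
We write $\equiv$ for equality modulo affine functions near $\phi=0$. By (4.3), tame chain homotopy equivalences preserve the logarithm of the twisted torsion up to $\equiv$.

On the walls, $d_0$ is bounded below by nonamenability, and $d_1$ is onto by duality. So the harmonic 1-cochains form a module $E$ of dimension $n$. The Whitney map followed by harmonic projection gives isomorphisms $W_\pm$ from $E$ onto the sum of the $\mathcal H_\Omega$ over the orbit of $\Omega^\pm$ [Do].

Choose smooth functions $h_\Omega$ on the discs with $h_{g\Omega}\circ g=h_\Omega+\phi(g)$. The Laplacian on 1-forms of $\mathbb H^2$ has spectrum $\{0\}\cup[\frac14,\infty)$. So the harmonic projection is a norm limit of operators of finite propagation. It is also a Riesz projection, so its conjugate by $e^{sh_\Omega}$ is analytic in $s$. It follows that $W_\pm^*W_\pm$ is tame.

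We identify $\mathcal H$ with the module $E\oplus E$ by the unitary parts of $W_\pm$. Then $W=(W_+,W_-)\colon E\to\mathcal H$ is tame, and
$$\|\hat\phi\alpha-h_\Omega\alpha\|\lesssim\|\alpha\|\qquad(\alpha\in\mathcal H_\Omega\cap\operatorname{dom}\hat\phi).\tag{4.4}$$

### 4.3. The cohomology of the pieces

Relative to its cusp tori, $N$ is homotopy equivalent to a 2-complex $K$ in which each torus has one vertex, two edges and one 2-cell. We call the lifts of the tori *horospheres*. Let $\mathcal K$ be the space of $\ell^2$ 1-cochains on the horospheres, and let $\kappa$ be its coboundary. Let $\varpi_0$ be the projection onto $\ker\kappa$. Write $d'$ for the coboundary on 1-cochains of $\widetilde K$, followed by restriction to the 2-cells off the horospheres. Put
$$L=\ker d'\cap\ker d_0^*,$$
and let $u\colon L\to\mathcal K$ be the restriction.

**Lemma 4.1.** (a) Every $\ell^2$ 2-cochain on $\widetilde K$ that vanishes on the horospheres is the coboundary of an $\ell^2$-cochain.

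(b) $(1-\varpi_0)u$ maps $L$ onto the range of $1-\varpi_0$.

*Proof.* (a) Fix a piece, with stabilizer $H$. Let $X$ be the 1-neighborhood of the convex hull of its limit set, and fix $o\in X$. After removing horoballs, $X$ is equivariantly homotopy equivalent to the corresponding component of $\widetilde K$. Represent the cochain $\xi$ by a closed 2-form $\omega$ on $X$ that vanishes on the horoballs and is bounded pointwise by nearby values of $|\xi|$.

Geodesic contraction to $o$ gives a primitive $\alpha$ of $\omega$ with
$$|\alpha(x)|\le\int_0^{d(o,x)}e^{-t}|\omega(x_t)|\,dt,$$
where $x_t$ is the point at distance $t$ from $x$ towards $o$. Choose $\delta<2$ larger than the critical exponent. As $x$ runs over the orbit $Ho$, the point $x_t$ lies within a bounded distance of any given orbit point for only $O(e^{\delta t})$ values of $x$. So the cochain obtained by integrating $\alpha$ has norm
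$$\lesssim\|\xi\|\int_0^\infty e^{(\delta/2-1)t}\,dt.$$
Its coboundary is $\xi$, up to the $\ell^2$-coboundary coming from the homotopy.

(b) Extend $\beta\in\mathcal K$ by zero. By (a) there is $\beta'$ with $d'\beta'=d'\beta$ whose restriction to the horospheres lies in $\ker\kappa$. The projection of $\beta-\beta'$ to $L$ is sent to $(1-\varpi_0)\beta$. ∎

By (a), $d'$ is onto, and $d_0$ is bounded below by nonamenability. So $L$ is a module of dimension $n+c$. The cochain complex of $\widetilde K$ is tamely homotopy equivalent to the two-term complex $\kappa u$. By (b), the space
$$L_0=\ker\kappa u=H^1(N;\ell^2G)$$
has dimension $n$.

Define a tame map $V\colon L\to\mathcal H$ as follows. Restrict to the two copies of $\Sigma$ through a cellular map, project to $E$, and apply $W_\pm$.

**Lemma 4.2.** $V$ maps $L_0$ isomorphically onto the range of $P$, and $W$ maps $E$ isomorphically onto the range of $Q$.

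*Proof.* We treat $V$; the proof for $W$ is the same, with $\Sigma\times I$ in place of $N$. Fix a piece with stabilizer $H$, and put $r_h=e^{-d(o,ho)}$ for $h\in H$. Then $\sum r_h^2<\infty$.

Choose a small closed disc $D_0$ in the domain of discontinuity, disjoint from its translates, and a smooth probability density $\mathsf m$ supported in $D_0$. For $f\in C^\infty(S^2)$, let $\bar f$ be the 0-cochain with value $\int f\circ h\,d\mathsf m$ on the $h$-translates of a set of representative vertices.

The set $hD_0$ has area $\asymp r_h^2$. If $h$ and $h'$ label adjacent vertices, then $hD_0\cup h'D_0$ has diameter $\lesssim r_h$. By the Poincaré inequality, the two values of $\bar f$ differ by $\lesssim r_h\inf_{hD_0}\mathcal M|df|$, where $\mathcal M$ is the Hardy–Littlewood maximal function. Hence
$$\|d\bar f\|^2\lesssim\int_{S^2}(\mathcal M|df|)^2\lesssim\|df\|^2.$$
So $df\mapsto[d\bar f]$ extends to a bounded equivariant map from exact $L^2$-forms to $L_0$.

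On the discs, $\bar f$ differs from the point values of $f$ by $O(r_h)$, which is square summable. Therefore $V[d\bar f]$ is the harmonic projection of $df$. We have thus built a bounded right inverse of $V$ on the range of $P$. Its image is closed and has dimension $n$, so it equals $L_0$. ∎

### 4.4. A two-term complex

The complex of $M$ is homotopy equivalent to the cone of the difference of the two restrictions from $N$ to $\Sigma$. By the above, this cone is tamely equivalent to the two-term complex
$$(W_+^{-1}V_+-W_-^{-1}V_-,\ \kappa u).$$
Row and column operations and (4.3) now give
$$F_M(\phi)\equiv\log\det\begin{pmatrix}V_\phi&W_\phi\\ \kappa_\phi u_\phi&0\end{pmatrix}.\tag{4.5}$$
The operators $V_\phi$ and $u_\phi$ respect the decomposition into pieces, and $W_\phi$ respects the decomposition into walls.

## 5. Determinants on the tree

### 5.1. A critical value formula

In this subsection, $V$ and $W=(W_+,W_-)$ are any equivariant maps into $\mathcal H$ with the following properties:

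- both are bounded below and have domains of dimension $n$;
- the range of $V$ splits over the pieces;
- $W$ respects the decomposition into walls, and $W_\pm$ are invertible.

For positive invertible $Y\in\mathfrak Z$, put
$$\mathcal B(Y)=\tfrac12\log\det(V^*YV)-\tfrac12\log\det(W^*YW).$$

**Proposition 5.1.** If $Y$ is a critical point of $\mathcal B$, then
$$\log\det\begin{pmatrix}V&W\end{pmatrix}=\log\det W_++\log\det W_-+\mathcal B(Y).$$

*Proof.* Replace $V$ by $Y^{1/2}V(V^*YV)^{-1/2}$, treat $W$ likewise, and replace $Y$ by $1$. Both sides change by the same amount. So we may assume that $V$ and $W$ are isometries and $Y=1$.

Put $P'=VV^*$ and $Q'=WW^*$. Criticality says that $\mathbb EP'=\mathbb EQ'$. Call this operator $D$, and put
$$A=Q'-D,\qquad T=(P'-D)A^{-1}.\tag{5.1}$$
The operator $A$ exchanges $\mathcal H_\Omega$ and $\mathcal H_{\Omega^*}$, with blocks $W_\pm W_\mp^*$. We have $Q'-P'=(1-T)A$, and
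$$\det(Q'-P')=\det\begin{pmatrix}V&W\end{pmatrix}^2,\qquad\det A=(\det W_+\det W_-)^2.$$
It remains to prove that $\det(1-T)=1$.

The operator $T$ maps $\mathcal H_\Omega$ into the sum of the spaces of the children of $\Omega$. It does so isometrically, because
$$\mathbb E\big((P'-D)^2\big)=D-D^2=A^2.$$

Root the tree, and write $\mathcal H=\mathcal H_\downarrow\oplus\mathcal H_\uparrow$ according to whether a disc points away from the root or towards it. Distinct discs pointing away from the root have disjoint sets of children, which again point away. So $T$ restricts to an isometry of $\mathcal H_\downarrow$. Since $T^*=A^{-1}TA$ and $A$ exchanges the two summands, $T^*$ preserves $\mathcal H_\uparrow$ and is power bounded there. Thus $T$ is block triangular with power bounded diagonal blocks, and its spectral radius is at most 1.

No disc is its own descendant, so $\operatorname{tr}T^m=0$ for $m\ge1$. By (2.1), $\int\log|1-r\lambda|\,d\mu_T=0$ for $0<r<1$. Fatou's lemma gives $\log\det(1-T)\ge0$. The reverse inequality follows from $r|1-\lambda|^2\le|1-r\lambda|^2$, which holds for $|\lambda|\le1$. ∎

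### 5.2. Nondegeneracy

By (4.2) and Lemma 4.2, $Y=1$ is a critical point in the untwisted case. Define $D$, $A$ and $T$ by (5.1) for the projections $P$ and $Q$ of Section 4.1. Then $T$ is simply restriction of harmonic forms from a disc to its children. Put $\Theta Z=\mathbb E(T^*ZT)$, that is,
$$\langle(\Theta Z)\alpha,\alpha\rangle=\sum_{\Omega'\text{ child of }\Omega}\langle Z\alpha|_{\Omega'},\alpha|_{\Omega'}\rangle\qquad(\alpha\in\mathcal H_\Omega).$$
A direct expansion gives
$$\mathbb E(QZQ-PZP)=A(Z-\Theta Z)A.\tag{5.2}$$

**Lemma 5.2.** $\Theta$ is a compact contraction of $\mathfrak Z$, and its only fixed points are the scalars.

*Proof.* The map $\Theta$ is positive and unital, hence a contraction. Let $\Omega=\Omega^\pm$. For a $C$-invariant set $S\subset\Omega$, the mean value inequality gives
$$\int_S|\alpha|^2\lesssim\operatorname{area}(S/C)\,\|\alpha\|^2,$$
where area is hyperbolic. So the sum defining $\Theta$, grouped into $C$-orbits of children, converges in norm, uniformly for $\|Z\|\le1$.

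Now consider the orbit of one child $\Omega'$, and choose $\Omega'\Subset U\Subset\Omega$. Restriction from $U$ to $\Omega'$ is a compact operator. So pulling $Z_{\Omega'}$ back to the harmonic forms on $U$ is a compact map of $Z$. Summing over $C$ is a bounded operation, since the translates of $U$ have bounded overlap. This proves compactness.

Suppose that $\Theta Z=Z$. Fix a disc $\Omega$ and a plane coordinate in which it is bounded. On each $m$-th generation descendant $\Omega'$, define a constant symmetric matrix $\mu_m$ by
$$\langle Z\xi|_{\Omega'},\xi|_{\Omega'}\rangle=\int_{\Omega'}\langle\mu_m\xi,\xi\rangle$$
for all constant forms $\xi$. Then $(\mu_m)$ is a bounded martingale, so it converges almost everywhere to some $\mu$.

Since the discs shrink, any $\alpha\in\mathcal H_\Omega$ is the $L^2$-limit of its averages over the $m$-th generation. Hence $\langle Z\alpha,\alpha\rangle=\int_\Omega\langle\mu\alpha,\alpha\rangle$, and the same holds on all descendants. These identities determine $\mu$. So $\mu$ defines a $G$-invariant measurable field of symmetric endomorphisms of $T^*S^2$. A lattice acts ergodically on $S^2$ and preserves no measurable line field [Su1]. Therefore $\mu$ is a constant scalar. ∎

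**Proposition 5.3.** Let $V$ and $W$ be isometries as in Section 5.1, and put $P'=VV^*$ and $Q'=WW^*$. Suppose that $\|Q'-Q\|$ and $\max_\Omega\|e_\Omega(P'-P)\|$ are sufficiently small. Then $\mathcal B$ has a unique critical point $Y\in1+\mathfrak Z_0$ near $1$, and
$$|\mathcal B(Y)|\lesssim\|\mathbb E(P'-Q')\|_2^2.$$
If $V$ and $W$ depend analytically on parameters, so does $Y$.

*Proof.* The gradient of $\mathcal B$ is
$$\nabla(Y)=\tfrac12\mathbb E\big(V(V^*YV)^{-1}V^*-W(W^*YW)^{-1}W^*\big).$$
It is analytic for $\|Y-1\|<\frac12$, with bounds independent of $V$ and $W$. Since $\operatorname{tr}(Y\nabla(Y))=0$, it vanishes as soon as its traceless part does.

The value $\nabla(1)=\frac12\mathbb E(P'-Q')$ is small in norm. The derivative at $1$ is $Z\mapsto\frac12\mathbb E(Q'ZQ'-P'ZP')$, which is close in norm to half of the map (5.2). By Lemma 5.2, that map is Fredholm of index zero, with kernel the scalars and range in $\mathfrak Z_0$. So it is invertible on $\mathfrak Z_0$. The implicit function theorem gives $Y$ and its analytic dependence.

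An operator $S$ on $\mathfrak Z_0$ that is symmetric for the trace satisfies $\|SZ\|_2\le\|S\|\,\|Z\|_2$. Indeed, for $\|Z\|_2=1$, Cauchy–Schwarz gives $\|SZ\|_2^{2^m}\le\|S^{2^m}Z\|_2$. Apply this to the Hessians along the segment from $1$ to $Y$, and to the inverse of their average. We obtain $\|Y-1\|_2\lesssim\|\nabla(1)\|_2$ and $|\mathcal B(Y)-\mathcal B(1)|\lesssim\|Y-1\|_2^2$. Finally, $\mathcal B(1)=0$. ∎

## 6. Proofs of the theorems

### 6.1. Closed manifolds

*Proof of Theorem 3.1.* There are no horospheres, so $L=L_0$. By (4.3), we may normalize $V$ and $W$ to be isometries. Let $\mathcal B_\phi$ be the function built from $V_\phi$ and $W_\phi$. Proposition 5.3, applied to their isometric parts, gives a critical point $Y_\phi$ that is analytic in $\phi$. By (4.3), (4.5) and Proposition 5.1,
$$F_M(\phi)\equiv\mathcal B_\phi(Y_\phi).$$
So $F_M$ is analytic near $0$. Since it is even, it remains to show that its Hessian at $0$ is
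$$\operatorname{Hess}(\phi,\psi)=\tfrac1{2\pi}\langle\phi,\psi\rangle.\tag{6.1}$$

**Step 1: a formula for the Hessian.** Write $V_{s\phi}=V+sV'+\frac{s^2}2V''+\cdots$. Twisting the identity $V^*V=1$ gives
$$V_{s\phi}^*V_{s\phi}=1+2sV^*V'+2s^2V'^*V'+O(s^3),$$
with $V^*V'$ self-adjoint. So the second derivative of $\frac12\log\det(V_{s\phi}^*V_{s\phi})$ at $0$ is
$$2\|(1-P)V'\|_2^2=\|[\hat\phi,P]\|_2^2.$$

Next, the $t$-derivative of $\frac12\log\det(V_{s\phi}^*e^{2tZ}V_{s\phi})$ is the trace of $Z$ against the projection onto the range of $e^{tZ}V_{s\phi}$. At $s=t=0$, this projection has derivative $[[\hat\phi,P],P]$ in $s$ and $[[Z,P],P]$ in $t$. The same holds for $W$ and $Q$. Hence the Hessian of $(\phi,Z)\mapsto\mathcal B_\phi(e^{2Z})$ at the origin is $\mathfrak q(\hat\phi+Z)$, where
$$\mathfrak q(X)=\|[X,P]\|_2^2-\|[X,Q]\|_2^2.$$

Fix $\phi$, and put $X=\hat\phi+\frac12\frac{d}{ds}Y_{s\phi}|_{s=0}$. Differentiating the critical point equation gives $\mathfrak q(X,Z)=0$ for all $Z\in\mathfrak Z$. Therefore
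$$\operatorname{Hess}(\phi,\psi)=\mathfrak q(X,\hat\psi+Z)\qquad\text{for every }Z\in\mathfrak Z.\tag{6.2}$$
By the computation (5.2), the same equation says that $\Theta X=X$, as quadratic forms on the domain of $\hat\phi$. This domain is preserved by $P$, $Q$, $A^{-1}$ and $T$, since these operators are tame.

**Step 2: a harmonic function.** For a function $f$ on a disc, let $\operatorname{Op}(f)$ be the quadratic form $\int f|\alpha|^2$ on harmonic forms. By (4.4), $X=\operatorname{Op}(h_\Omega)+Z_0$ with $Z_0\in\mathfrak Z$. By Lemma 5.2, the Cesàro means of $\Theta^mZ_0$ converge in norm to a scalar. Adding a scalar to $X$ changes nothing, so we may assume that they converge to $0$.

Let $h^m$ be the function on $S^2$ that equals $h_\Omega$ on each $m$-th generation descendant $\Omega$ of $\Omega^+$ or $\Omega^-$. On a descendant of generation $l\le m$, the identity $\Theta X=X$ gives
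$$\operatorname{Op}(h^m)=X-\Theta^{m-l}Z_0.\tag{6.3}$$
The function $h^m-h^0$ is $C$-invariant. It is square integrable on $\Omega^\pm/C$, by (4.4) and the boundedness of $[\hat\phi,T]$. Since the critical exponent of $C$ is less than 2, $h^0$ and hence $h^m$ are integrable on $S^2$.

Let $f_m$ be the Cesàro means of the $h^m$, and let $U_m(x)=\int f_m\,d\nu_x$ be their harmonic extensions to $\mathbb H^3$. Here $\nu_x$ is the visual probability measure. We claim that $U_m$ converges locally uniformly to a function $U$ with
$$U(gx)=U(x)+\phi(g)\qquad(g\in G).\tag{6.4}$$

Let $x$ range in a compact set, and take $l$ large. Each descendant $\Omega$ of generation $l$ then lies in $\{|z|<\frac12\}$, for a coordinate in which
$$d\nu_x=\frac{dA}{\pi(1+|z|^2)^2}=\frac1\pi\sum_{j\ge0}(-1)^j(j+1)\,|\operatorname{Re}(z^jdz)|^2\,dA.$$
It follows that $|\int_\Omega f\,d\nu_x|\lesssim\|\operatorname{Op}(f)\|\,\nu_x(\Omega)$ whenever $\operatorname{Op}(f)$ is bounded. Apply this to differences of Cesàro means and use (6.3). We find that $\int_\Omega h^m\,d\nu_x$ converges in the Cesàro sense, with errors $o(1)\,\nu_x(\Omega)$ uniformly in $\Omega$. This proves convergence.

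If we start from a different wall, the generation of each sufficiently deep disc is shifted by a bounded amount. This does not change Cesàro limits. So $U$ does not depend on the initial wall, and (6.4) follows. Consequently $dU$ is the harmonic representative of $\phi$.

**Step 3: the flux through $\Sigma$.** Let $\psi$ be dual to $\Sigma$, and represent it by a Thom form $\eta$, positive in the direction of $\Omega^+$. The class $\psi$ assigns an integer height to each piece. Choose $\hat\psi+Z$ in (6.2) to act on the discs of each piece by that height. This operator commutes with $P$, and its value on $\Omega^-$ exceeds its value on $\Omega^+$ by 1.

Write $Q_{+-}=e_{\Omega^+}Qe_{\Omega^-}$. With the inner product of the von Neumann trace of $C$, we obtain
$$\operatorname{Hess}(\phi,\psi)=2\langle XQ_{+-}-Q_{+-}X,\ Q_{+-}\rangle.$$
By (6.3), $\operatorname{Op}(f_m)-X\to0$ in norm on $\Omega^\pm$. So (4.1) gives
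$$\operatorname{Hess}(\phi,\psi)=\lim_{m\to\infty}\frac1{\pi^2}\int_{(\Omega^+\times\Omega^-)/C}\frac{f_m(z)-f_m(w)}{|z-w|^4}\,dA(z)\,dA(w).\tag{6.5}$$

For a unit tangent vector $v$, let $v_\pm$ be the endpoints of its geodesic. Differentiating the Poisson kernel gives
$$\langle\eta,dU_m\rangle(x)=\frac1{4\pi}\int_{T^1_x}\eta(v)\big(f_m(v_+)-f_m(v_-)\big)\,dv.$$
Lift $\eta$ to a compactly supported form on $\mathbb H^3/C$, and integrate this identity there. The integral converges absolutely. The Liouville measure is $4|z-w|^{-4}dA(z)\,dA(w)\,dt$. The integral of $\eta$ along a geodesic is $\pm1$ if its endpoints lie in different discs, and is $0$ otherwise. Hence
$$\int_{\mathbb H^3/C}\langle\eta,dU_m\rangle=\frac2\pi\int_{(\Omega^+\times\Omega^-)/C}\frac{f_m(z)-f_m(w)}{|z-w|^4}\,dA(z)\,dA(w).$$
The left side tends to $\int_M\langle\eta,dU\rangle=\langle\phi,\psi\rangle$. Comparing with (6.5), we obtain (6.1) when $\psi$ is dual to $\Sigma$.

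**Step 4: all classes.** Let $\Delta_M$ be the difference of the two sides of (6.1). It is invariant under deck transformations, and is multiplied by the degree under pullback. Passing to a regular cover and averaging, we obtain
$$\Delta_{M'}(p^*\phi,\psi')=\Delta_M(\phi,p_!\psi')$$
for every finite cover $p\colon M'\to M$, where $p_!$ is the transfer.

Every immersed closed oriented quasi-Fuchsian surface gives a wall group in some finite cover. So Step 3 shows that $\Delta_M(\phi,\psi)=0$ whenever $\psi$ is dual to such a surface. By Liu–Marković [LM], every class in $H_2(M;\mathbb Q)$ has a positive multiple represented by a connected surface of this kind. Therefore $\Delta_M=0$. ∎

### 6.2. Cusped manifolds

Fix $\phi$, and write $x_s$ for $x_{s\phi}$. Put $\rho=s^2\log(1/|s|)$. We write $\approx$ for equality modulo affine functions of $s$ and errors $o(\rho)$. Analytic functions of $s$ are $\approx0$.

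On a horosphere we use the Fourier transform, with variable $k\in[-\pi,\pi]^2$ and measure $dk/4\pi^2$. Let $(\phi_1,\phi_2)$ be the values of $\phi$ on the two edges of the torus. Up to the sign of $s$, the symbol of $\kappa_s$ is $\det(\ell_s(k),\,\cdot\,)$, where
$$\ell_s(k)=(e^{ik_1+s\phi_1}-1,\ e^{ik_2+s\phi_2}-1).$$
The projection $\varpi_s$ onto $\ker\kappa_s$ projects onto the line $\mathbb C\ell_s(k)$. It does not converge to $\varpi_0$ in norm, and this is the source of the logarithm.

Let $p_\varepsilon$ be the projection onto frequencies $|k|<\varepsilon$, on all horospheres. For an operator on $\mathcal K$, let $\mathbb E'$ denote its block diagonal part with respect to the horospheres.

By Lemmas 4.1 and 4.2, $V^*V+u^*u$ is invertible. At the cost of an analytic term in (4.5), we may therefore assume that
$$V_s^*V_s+u_s^*u_s=1,\qquad W_s^*W_s=1,$$
with all operators analytic in $s$. Put $\Gamma_s=u_su_s^*$.

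**Lemma 6.1.** The operator $\Gamma_s-\varpi_s$ is invertible if and only if $u_{s,2}=(1-\varpi_s)u_s$ is onto the range of $1-\varpi_s$ and $V_s$ is bounded below on $L_s=\ker u_{s,2}$. In that case
$$\det(\Gamma_s-\varpi_s)=\det(u_{s,2}u_{s,2}^*)\,\det\big((V_s|_{L_s})^*V_s|_{L_s}\big).$$
Moreover, the inverse of the compression of $V_s^*V_s$ to $L_s$, extended by zero, is $1-u_s^*(\Gamma_s-\varpi_s)^{-1}u_s$.

*Proof.* Drop the index $s$, and put $u_1=\varpi u$. Then
$$\Gamma-\varpi=\begin{pmatrix}u_1u_1^*-1&u_1u_2^*\\u_2u_1^*&u_2u_2^*\end{pmatrix}.$$
If this is invertible, then $u_2^*$ is bounded below. If $u_2$ is onto, the Schur complement is $u_1\mathsf ku_1^*-1$, where $\mathsf k$ is the projection onto $\ker u_2$. On that kernel, $V^*V$ compresses to $1-\mathsf ku_1^*u_1\mathsf k$. This proves the first two assertions.

For the last one, put $y=(\Gamma-\varpi)^{-1}uw$ and $x=w-u^*y$. Then $ux=-\varpi y$, so $x\in\ker u_2$. Also $V^*Vx-w=-u_2^*y$ is orthogonal to $\ker u_2$. ∎

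In particular, $R=(\Gamma_0-\varpi_0)^{-1}$ exists. Put $g=\mathbb E'R$, and write $g(k)$ for its symbol on a given horosphere.

**Lemma 6.2.** Let $x$ be a norm limit of polynomials in $\varpi_0$ and equivariant operators of finite propagation. As $\varepsilon\to0$:

(a) $\|p_\varepsilon(x-\mathbb E'x)p_\varepsilon\|\to0$ if $x$ acts on $\mathcal K$;

(b) $\|p_\varepsilon xe_\Omega\|\to0$ if $x$ maps $\mathcal H$ to $\mathcal K$.

*Proof.* If a set $S$ of edges meets each horosphere in a bounded number of edges, then $\|p_\varepsilon1_S\|=O(\varepsilon)$.

Suppose first that $x$ has finite propagation. A bounded neighborhood of a wall meets each horosphere in a set of bounded size, which gives (b). For (a), order the horoballs by their distance from a base point. By hyperbolicity, a horoball can come close to an earlier one only near its own closest point to the base point. So $x-\mathbb E'x=1_Sx_1+x_21_S$ for a set $S$ as above and bounded operators $x_1,x_2$. This gives (a).

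For a monomial $x=x'\varpi_0x''$, we use induction on the number of factors $\varpi_0$. Given $\eta>0$, write $\varpi_0=\varpi'+p_\eta\varpi''p_\eta$, where $\varpi'$ has a continuous symbol, $\varpi''$ is block diagonal and $\|\varpi''\|\le1$. The operator $\varpi'$ is a limit of operators of finite propagation, so the inductive hypothesis covers $x'\varpi'x''$.

In the remaining term, take $\varepsilon<\eta$. By induction, $p_\eta x'p_\eta$ and $p_\eta x''p_\eta$ are within $o(1)$ of block diagonal operators as $\eta\to0$, which proves (a). Likewise $\|p_\eta x''e_\Omega\|=o(1)$, which proves (b). ∎

**Lemma 6.3.** Regard $\mathcal E_{\mathbb T}$ as a $2\times2$ matrix. On a horosphere over $\mathbb T$, as $k\to0$,
$$g(k)=\big((1+\mathcal E_{\mathbb T})^{-1}-\varpi_0(k)\big)^{-1}+o(1).$$

*Proof.* We first compute one matrix entry of $g(k)$. Let $\mathcal U=u\circ(V|_{L_0})^{-1}$. By Lemma 6.1,
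$$\mathcal U\mathcal U^*=\Gamma_0-\Gamma_0R\Gamma_0=-\varpi_0-\varpi_0R\varpi_0.$$
By the proof of Lemma 4.2, $\mathcal U$ sends the harmonic projection of $df$ to the restriction of $d\bar f-d\xi$. Here $\xi\in\ell^2$ depends boundedly and equivariantly on $df$.

Put the parabolic point at infinity, and use lattice coordinates on the plane. Then $\|df\|^2=\int_{\mathbb R^2}\mathcal E_{\mathbb T}(k)|\hat f(k)|^2\,dk/4\pi^2$. On the horosphere, $\bar f$ samples the convolution of $f$ with a smooth probability density. The term $d\xi$ and the frequencies $k+2\pi j$ with $j\ne0$ contribute $O(|k|)$ to the norm of $\mathcal U$ at frequency $k$. So the square of that norm is $|\ell_0(k)|^2/\mathcal E_{\mathbb T}(k)+o(1)$. If $k\to0$ with $k/|k|\to\ell$, it follows that
$$\langle g(k)\ell,\ell\rangle\to-1-1/\mathcal E_{\mathbb T}(\ell).\tag{6.6}$$

Next, decompose all of $\mathcal K$ under the stabilizer $\mathbb Z^2$ of the horosphere. This group permutes the other horospheres freely. So the fibers can be identified with a fixed space $\mathbb C^2\oplus\mathcal K'$, on which $\varpi_0$ acts as $\varpi_0(k)\oplus\varpi'$ with $\varpi'$ independent of $k$. The fibers $\Gamma(k)$ of $\Gamma_0$ are strongly continuous in $k$, because $\Gamma_0$ is a norm limit of operators of finite propagation.

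As $k\to0$ in the direction $\ell$, the uniformly invertible self-adjoint operators $\Gamma(k)-(\varpi_0(k)\oplus\varpi')$ converge strongly to $\Gamma(0)-(\ell\ell^*\oplus\varpi')$. Hence so do their inverses. Thus $g(k)$ tends to a real symmetric matrix $g_\ell$.

Consider the vectors $y$ for which the $\mathcal K'$-component of $(\Gamma(0)-0\oplus\varpi')y$ vanishes. Let $\mathcal L$ be the set of pairs formed by the $\mathbb C^2$-components of $y$ and $\Gamma(0)y$. For every $\ell$,
$$\mathcal L=\{(g_\ell w,\ w+\ell\ell^*g_\ell w):w\in\mathbb C^2\}.$$
In particular, $\mathcal L$ is two-dimensional. Taking $w=\ell$ and using (6.6), we see that $\mathcal L$ contains a pair $(y,\xi)$ with
$$\xi=-\ell/\mathcal E_{\mathbb T}(\ell),\qquad\langle y-\xi,\ell\rangle=-1.$$
These vectors $\xi$ span $\mathbb C^2$. So $\mathcal L$ is a graph $y=S\xi$, where $S$ is real symmetric because $g_\ell$ is. Moreover $\langle(S-1)\ell,\ell\rangle=\mathcal E_{\mathbb T}(\ell)$ for all real unit vectors $\ell$. Therefore $S=1+\mathcal E_{\mathbb T}$ and $g_\ell=(S^{-1}-\ell\ell^*)^{-1}$. ∎

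*Proof of Theorem 3.2.* Put $\delta=\varpi_s-\varpi_0$. Then $|\delta(k)|\lesssim\min(1,|s|/|k|)$, so
$$\|\delta\|_1=O(|s|),\qquad\|\delta\|_2^2=O(\rho),\qquad\|\delta\|_3^3=O(s^2),\qquad\|(1-p_\varepsilon)\delta\|=O(|s|/\varepsilon).\tag{6.7}$$

**Step 1: invertibility.** Since $0<(1+\mathcal E_{\mathbb T})^{-1}<1$, the matrix $(1+\mathcal E_{\mathbb T})^{-1}-\varpi$ is invertible for every rank one orthogonal projection $\varpi$, with a uniform bound. By Lemma 6.3 and (6.7), $1-g\delta$ is uniformly invertible for small $s$.

By Lemma 6.2(a) and (6.7), the same holds for $1-R\delta$. So $R_s=(\Gamma_0-\varpi_s)^{-1}$ and $(\Gamma_s-\varpi_s)^{-1}$ exist and are uniformly bounded. Also $R_s-R=R\delta R_s$.

**Step 2: the critical point.** Let $P_s$ and $Q_s$ be the projections onto $V_sL_s$ and $W_sE$. Then $\|Q_s-Q\|=O(|s|)$. Put $x=u_0V_0^*$. Lemma 6.1 gives
$$P_s-P=-x^*R\,\delta\,R_sx+O(|s|).$$
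By Lemma 6.2(b), $\|e_\Omega x^*Rp_\varepsilon\|\to0$ as $\varepsilon\to0$. Together with (6.7), this yields
$$\max_\Omega\|e_\Omega(P_s-P)\|\to0,\qquad\|\mathbb E(P_s-Q_s)\|_2^2=o(\rho).$$
So Proposition 5.3 applies, and gives a critical value that is $o(\rho)$.

Now factor $\kappa_s$ through $1-\varpi_s$ in (4.5), and split $L$ into $L_s$ and its orthogonal complement. Proposition 5.1 and Lemma 6.1 give
$$F_M(s\phi)\approx\sum_{\mathbb T}\int\log|\ell_s(k)|\,\frac{dk}{4\pi^2}+\tfrac12\log\det(\Gamma_s-\varpi_s).\tag{6.8}$$

**Step 3: reduction to a single horosphere.** Let $\dot\Gamma$ be the derivative of $\Gamma_s$ at $0$. Then
$$\log\det(\Gamma_s-\varpi_s)=\log\det(\Gamma_0-\varpi_s)+s\operatorname{tr}(\dot\Gamma R_s)+O(s^2).$$
By (6.7), the middle term is $s\operatorname{tr}(\dot\Gamma R)+O(s^2)$. Hence $\log\det(\Gamma_s-\varpi_s)\approx\log\det(1-R\delta)$.

The spectrum of $R\delta$ stays bounded and away from $1$. So (2.1) and (6.7) give
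$$\log\det(1-R\delta)=-\operatorname{tr}(R\delta)-\tfrac12\operatorname{tr}(R\delta R\delta)+O(s^2).$$
The same expansion holds with $g$ in place of $R$. The first terms agree, because $\delta$ is block diagonal. The second terms differ by $\frac12\operatorname{tr}\big(((R-g)\delta)^2\big)$, which is $o(\rho)$ by Lemma 6.2(a) and (6.7). Therefore (6.8) becomes
$$F_M(s\phi)\approx\sum_{\mathbb T}\int\Big(\log|\ell_s(k)|+\tfrac12\log\big|\det(1-g(k)\delta(k))\big|\Big)\frac{dk}{4\pi^2},$$
where the determinant is now that of a $2\times2$ matrix.

**Step 4: the integral.** Fix a small $\varepsilon$. The region $|k|\ge\varepsilon$ contributes an analytic function of $s$. For $|k|<\varepsilon$, define a Hermitian form $\mathcal E_k$ by
$$(1+\mathcal E_k)^{-1}=g(k)^{-1}+\varpi_0(k).$$
By Lemma 6.3, $\mathcal E_k\to\mathcal E_{\mathbb T}$ as $k\to0$. We have $1-g\delta=g\big((1+\mathcal E_k)^{-1}-\varpi_s\big)$, and
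$$|\ell_s|^2\,\big|\det\big((1+\mathcal E_k)^{-1}-\varpi_s\big)\big|=\frac{\mathcal E_k(\ell_s)}{\det(1+\mathcal E_k)}.$$
So, up to a term independent of $s$, the integrand is $\frac12\log\big(\mathcal E_k(\ell_s)/\mathcal E_k(\ell_0)\big)$.

To leading order, $\ell_s=ik+s\phi|_{\mathbb T}$. For $|k|>|s|$, Taylor expansion in $s$ therefore gives
$$\frac12\log\frac{\mathcal E_k(\ell_s)}{\mathcal E_k(\ell_0)}=s\,a(k)+\frac{s^2}2\cdot\frac{\mathcal E_{\mathbb T}(\phi|_{\mathbb T})+o(1)}{\mathcal E_{\mathbb T}(k)}+O\Big(\frac{|s|^3}{|k|^3}\Big).$$
Here $a(k)=O(1/|k|)$, and $o(1)$ refers to $k\to0$. The cross term between $ik$ and $\phi|_{\mathbb T}$ does not contribute to the leading coefficient of $s^2$, because $\mathcal E_{\mathbb T}$ is real.

The first term integrates to a linear function of $s$ plus $O(s^2)$. The last term and the region $|k|\le|s|$ contribute $O(s^2)$. Since $\mathcal E_{\mathbb T}$ has determinant 1,
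$$\int_{|s|<|k|<\varepsilon}\frac{dk}{\mathcal E_{\mathbb T}(k)}=2\pi\log\frac1{|s|}+O(1).$$
Summing over the cusps, we obtain $F_M(s\phi)\approx\frac{1}{4\pi}\mathcal E(\phi)\,\rho$. The affine part is determined by evenness and by $F_M(0)=\operatorname{vol}(M)/6\pi$. ∎

## 7. Example

Let $M$ be the complement of the figure-eight knot. Its volume is $2.02988\ldots$, and its cusp shape is $\zeta=2\sqrt3\,i$. So $\mathcal E(\alpha)=2\sqrt3$, and Theorem 3.2 gives
$$\log\tau^{(2)}(M,\alpha)(e^s)=0.10768\ldots+\Big(\frac{\sqrt3}{2\pi}+o(1)\Big)s^2\log\frac1{|s|}.$$

The ordered triangulation with two tetrahedra in [GY, Section 5] gives the presentation
$$G=\langle g_2,g_3,g_4\mid g_3g_4g_2g_3^{-1}g_4^{-1},\ g_2g_4g_2^{-1}g_3\rangle,$$
with $\alpha(g_2)=0$, $\alpha(g_3)=-1$ and $\alpha(g_4)=1$. After simplification by the relations, its twisted Neumann–Zagier matrix is
$$\mathbf B=\begin{pmatrix}-g_4&g_3-g_4g_3-1\\ g_2g_4+g_3^{-1}-1&g_2g_4\end{pmatrix}.$$
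There are two $Z$-curves, on which $\alpha$ takes the values $\pm1$, so $|a|=2$. By Corollary 3.4,
$$\tfrac12\log\big(\det(\mathbf B,\alpha)(e^s)\,\det(\mathbf B,\alpha)(e^{-s})\big)=\frac{\operatorname{vol}(M)}{6\pi}+|s|+\Big(\frac{\sqrt3}{2\pi}+o(1)\Big)s^2\log\frac1{|s|}.$$
Thus this $2\times2$ matrix over $\mathbb Z[G]$ yields the volume and the normalized length of the longitude without solving the gluing equations.
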